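\documentclass[12pt]{amsart}
\usepackage{amssymb,a4wide}

\newcommand{\C}{{\mathbb C}}
\newcommand{\B}{{\mathbb B}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\db}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cS}{{\mathcal S}}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\Det}{det}

\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}

\title[The canonical solution to $\bar\partial$ in several variables]
{Schatten classes and the canonical solution operator to $\bar\partial$
for plurisubharmonic polynomial weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every plurisubharmonic polynomial $\phi$ on $\C^n$ and every form degree,
we determine when the canonical solution operator to $\db$ on
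$L^2(e^{-2\phi})$ is compact and to which Schatten classes it belongs. The
criterion involves the Levi form of $\phi$ and the size of the analytic balls
on which $\phi$ is almost pluriharmonic. The proof also counts the eigenvalues
of the complex Laplacian for the weights $\nu\phi$, up to factors $\nu^\eps$,
when $\phi$ is an arbitrary smooth plurisubharmonic function.
\end{abstract}

\maketitle

\section{Introduction}

Let $\phi$ be a smooth plurisubharmonic function on $\C^n$, with Levi matrix
$\phi''=(\phi_{j\bar k})$, and let $1\le q\le n$. We consider $(0,q)$-forms
with the norm
$$
\|\alpha\|^2=\int_{\C^n}|\alpha|^2e^{-2\phi}\,dm,
$$
where $dm$ is Lebesgue measure. The canonical solution operator $T_q$ assigns
to a $\db$-closed form $\alpha$ the solution of $\db\beta=\alpha$ of least
norm. When we say that $T_q$ is compact, we mean in particular that it is
defined on all closed forms of finite norm. We write
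$\Box_q=\db\db^*+\db^*\db$ for the complex Laplacian.

An {\it analytic $q$-ball} of radius $r$ centered at $z$ is a holomorphic map
$F$ from a neighborhood of the closed unit ball of $\C^q$ to $\C^n$ such that
$$
F(0)=z\quad\hbox{and}\quad r|\xi|\le|F'(\zeta)\xi|\le2r|\xi|,
\qquad |\zeta|\le1,\ \xi\in\C^q.
$$
Its {\it cost} is the mean of $\phi\circ F$ over the unit sphere minus
$\phi(z)$. We denote by $\rho_q(z)\in(0,\infty]$ the supremum of the radii of
the analytic $q$-balls centered at $z$ with cost less than $1$.

If $n=1$ and $\Delta\phi$ is doubling, then $\rho_1(z)$ is comparable to the
radius of the disc around $z$ that has $\Delta\phi$-mass one, and the theory
started by Christ \cite{christ} gives complete answers. The operator $T_1$ is
compact exactly when $\rho_1\to0$ at infinity, by Marzo and Ortega-Cerd\`a
\cite{mo}. Constantin and Ortega-Cerd\`a \cite{co} proved that it lies in the
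Schatten class $\cS^p$ exactly when $p>2$ and $\int\rho_1^{p-2}\,dm<\infty$.

In several variables the eigenvalues of $\phi''$ may have very different
sizes, and the directions in which $\phi''$ is small may vary rapidly. The
results known to us require further structure. They cover weights whose
smallest Levi eigenvalue tends to infinity and decoupled weights \cite{hh,bh},
weights with comparable eigenvalues or a single scale function \cite{da1,lwz},
sums of squares of monomials in $\C^2$ \cite{da2}, and the restriction of $T_1$
to forms with holomorphic coefficients when the monomials are orthogonal
\cite{hl}. We know of no criterion for general plurisubharmonic polynomials,
which are the model weights for domains of finite type.

In this paper we settle the problem for all plurisubharmonic polynomials and
all $q$. We prove that $T_q$ is compact if and only if $\rho_q(z)\to0$ as
$|z|\to\infty$, that it never belongs to $\cS^{2n}$, and that it belongs to
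$\cS^p$, $p>2n$, if and only if
\begin{equation}\label{crit}
\int_{\C^n}\rho_q^{\,p}\,\det\bigl(\phi''+\rho_q^{-2}I\bigr)\,dm<\infty .
\end{equation}
(The integrand is infinite where $\rho_q=\infty$.) This is Theorem \ref{main}.
It rests on a counting law of the kind that Fefferman and Phong \cite{feff}
found for Schr\"odinger operators. The number of eigenvalues of $\Box_q$ below
$\lambda$ grows with the same exponent as
\begin{equation}\label{vol}
M(\lambda)=\int_{\{\rho_q^{-2}<\lambda\}}\det(\phi''+\lambda I)\,dm,
\end{equation}
and this exponent is rational. In Theorem \ref{smooth} we obtain a local
version of this law for the weights $\nu\phi$, $\nu\to\infty$, where $\phi$ is
any smooth plurisubharmonic function. It holds at all energies $\lambda\ge1$,
whereas the asymptotic formula of Demailly \cite{dem2} concerns
$\lambda\sim\nu$. For related results on Riemann surfaces and on domains in
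$\C^2$, see \cite{ms} and \cite{fu}. Our upper bounds for the counting function
lose an arbitrarily small power. This does not affect the criteria above, but
we do not obtain a characterization of the boundedness of $T_q$.

The use of families of analytic manifolds as obstructions, and of bounded
functions with large Hessian as a source of estimates, goes back to Catlin
\cite{cat1,cat2}. In general the two do not match. Wang, Yuan and Zhang
\cite{wyz} have even found a smooth pseudoconvex domain with a disc in its
boundary and a compact $\db$-Neumann operator. We connect them through charts
in which the metric $\phi''+\lambda I$ is nearly Euclidean. In Section 3 we
construct such charts one variable at a time. The main point is that a
degenerate chart can always be prolonged, because an algebraic Monge--Amp\`ere
foliation of the kind that arises here is holomorphic. In Section 4 we show that
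both the forms of low energy and the analytic balls of small cost live where a
certain envelope lies far below its obstacle. We then bound the Monge--Amp\`ere
mass of this set by the number of charts with $q$ flat directions. In Section 5
we show that these charts produce small eigenvalues, and we deduce the main
results.

\section{Preliminaries}

We write $\B$ or $\B^k$ for the unit ball of $\C^k$, $\Det_k$ for the upper left
$k\times k$ minor of a matrix ($\Det_0=1$), and
$$
\varphi_\lambda=\phi+\lambda|z|^2 .
$$
Taking Schur complements, we get
\begin{equation}\label{schur}
\lambda\Det_k\varphi_\lambda''\le\Det_{k+1}\varphi_\lambda''.
\end{equation}
An analytic ball can be shrunk to any smaller radius without increasing its
cost. It can also be translated, so $\rho_q$ is lower semicontinuous.

Let $Q(\alpha)=\|\db\alpha\|^2+\|\db^*\alpha\|^2$. The test forms are a core
for $Q$. For a Hermitian matrix $H$ put
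$H[\alpha]=\sum'_J\sum_{j,k}H_{j\bar k}\alpha_{jJ}\overline{\alpha_{kJ}}$.
This is at least $|\alpha|^2$ times the sum of the $q$ smallest eigenvalues of
$H$. The twisted Kohn--Morrey--H\"ormander formula, with twisting factors $1$
and $1-e^b$, gives the following.

\begin{Lemma}\label{kmh}\cite[Chapter 2]{straube}
For every test form $\alpha$ and every $C^{1,1}$ function $b\le0$,
$$
Q(\alpha)={\sum_J}'\|\db\alpha_J\|^2+2\int\phi''[\alpha]e^{-2\phi}dm,
\qquad \int e^b\,b''[\alpha]e^{-2\phi}dm\le Q(\alpha).
$$
\end{Lemma}

If $\Box_q\alpha=0$, then $\alpha$ has holomorphic coefficients and
$\db^*\alpha=0$. Integration by parts gives $\int b''[\alpha]e^{-2\phi}dm=0$
for all test functions $b$. Taking $b=|z|^2\chi(z/s)$ with a cutoff $\chi$ and
letting $s\to\infty$, we find $\alpha=0$. Hence, if $\Box_q$ has discrete
spectrum, then it is invertible and $T_q^*T_q=\Box_q^{-1}$ on closed forms. We
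also recall that for real functions with $\sum\chi_i^2=1$,
\begin{equation}\label{ims}
\sum_iQ(\chi_i\alpha)=Q(\alpha)+\sum_i\int|\db\chi_i|^2|\alpha|^2e^{-2\phi}dm .
\end{equation}

\begin{Theorem}\label{hor}\cite{horm,dem1}
Let $\psi$ be plurisubharmonic on $\C^n$ with $\psi''\ge H$, where $H$ is
continuous and positive definite. For a closed $(0,1)$-form $\beta$ the
equation $\db u=\beta$ has a solution with
$\int|u|^2e^{-2\psi}dm\le C\int|\beta|_H^2e^{-2\psi}dm$, provided the right
side is finite.
\end{Theorem}

We denote by $\MA(u)$ the Bedford--Taylor extension of $\det u''\,dm$ to
continuous plurisubharmonic functions \cite{bt2}. Two such functions that agree
outside a compact subset of an open set give it the same mass. The comparison
principle states that if $E=\{u_1<u_2\}$ is relatively compact in the domain,
then $\MA(u_2)(E)\le\MA(u_1)(E)$. The next lemma uses the translation argument
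of \cite{bt1}.

\begin{Lemma}\label{obst}
Let $\theta\ge0$, and let $\mathcal C$ be the class of plurisubharmonic
functions on $\C^k$ whose Levi form has trace at least $\theta$ on every
$q$-dimensional subspace, in the sense of distributions. Let $\psi$ be smooth,
and suppose that some $u_0\in\mathcal C$ satisfies $u_0\le\psi$, with equality
outside a ball $B$. Then there is a largest $u\in\mathcal C$ with $u\le\psi$.
It is $C^{1,1}$, and $|D^2u|\le C\sup_{2B}|D^2\psi|$ on $B$. At almost every
point of $\{u<\psi\}$, either $\det u''=0$ or the $q$ smallest eigenvalues of
$u''$ have sum $\theta$.
\end{Lemma}

\begin{proof}
The class $\mathcal C$ is defined locally. It is closed under translations,
averages, maxima and regularized increasing limits. So $u$ exists by Choquet's
lemma, and $u=\psi$ outside $B$. Let $A=\sup_{2B}|D^2\psi|$. For small $h$ the
function
$$
\tilde u(z)=\tfrac12\bigl(u(z+h)+u(z-h)\bigr)-A|h|^2
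$$
lies below $\psi$ on $\frac32B$. Thus $\max(u,\tilde u)$, extended by $u$
outside $\frac32B$, is a competitor, and $\tilde u\le u$ there. Hence
$D^2u\le2A$, which together with $\Delta u\ge0$ gives the bound on $D^2u$.

Suppose that $u(z_1)<\psi(z_1)$ and that $u$ has a second order Taylor
polynomial $p$ at $z_1$ satisfying neither alternative. For small $\eps>0$, and
then small $s>0$, we may replace $u$ on $B(z_1,s)$ by
$\max\bigl(u,p+\eps(s^2/2-|z-z_1|^2)\bigr)$. This contradicts maximality.
\end{proof}

A holomorphic function $f$ is {\it algebraic of degree at most $d$} if
$p(\zeta,f(\zeta))=0$ for some polynomial $p\ne0$ of degree at most $d$.

\begin{Lemma}\label{normal}
Let $U$ be a connected Riemann domain over $\C^k$. Let $f_i$ be algebraic
functions of bounded degree, holomorphic on open sets that exhaust $U$, and
uniformly bounded on some nonempty open set $U_0$. Then a subsequence converges
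locally uniformly on $U$ to an algebraic function.
\end{Lemma}

\begin{proof}
After normalizing, we may assume that the polynomials $p_i(\zeta,s)$ converge
to some $p\ne0$. Let $a(\zeta)$ be the leading coefficient of $p$ in $s$, and
let $E\subset\{a\ne0\}$ be a connected compact set meeting $U_0$. If $A$ is
large, $p$ has no zeros on $E\times\{|s|=A\}$. So for large $i$ we have
$|f_i|\ne A$ on $E$, and hence $|f_i|<A$ on $E$. The set $\{a\ne0\}$ is
connected, and the maximum principle extends local boundedness across
$\{a=0\}$. Now apply Montel's theorem.
\end{proof}

We use the basic properties of semialgebraic sets \cite{bcr} freely. The last
result we need is the one parameter case of a theorem of Comte, Lion and Rolin.

\begin{Theorem}\label{clr}\cite{clr}
Let $E_\lambda$ be a semialgebraic family of sets of finite, positive volume.
Then the volume of $E_\lambda$ is asymptotic to
$c\lambda^\kappa(\log\lambda)^\ell$ as $\lambda\to\infty$, with $c>0$, $\kappa$
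rational and $\ell\ge0$ an integer.
\end{Theorem}

\section{Charts adapted to the weight}

In this section $\phi$ is a plurisubharmonic polynomial of degree at most $D$,
and constants depend only on $D$ and the dimension. Let $\varphi_\lambda(z,z')$
be the polarization of $\varphi_\lambda$, holomorphic in $z$ and
antiholomorphic in $z'$. For a holomorphic map $\Phi$ put
$$
G_{i\bar j}(\zeta,\zeta')=\partial_{\zeta_i}\partial_{\bar\zeta'_j}\,
\varphi_\lambda(\Phi(\zeta),\Phi(\zeta')).
$$
Since $\phi$ is plurisubharmonic,
\begin{equation}\label{deriv}
\lambda\|\Phi'(\zeta)\|^2\le\|G(\zeta,\zeta)\|.
\end{equation}

Let $\phi$ be given on $\C^k$. A {\it $\lambda$-chart of radius $R$} at $y$ is
a holomorphic map $\Phi:\B^k\to\C^k$ with
$$
\Phi(0)=y,\qquad G(\zeta,0)=R^2I,\qquad\|G(\zeta,\zeta')-R^2I\|\le R^2/2 .
$$
Now let $\phi$ be given on $\C^{k+1}$, $k\ge0$, and write $\zeta=(w,x)$ for the
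points of $P=\B^k\times\D$. A {\it $\lambda$-box of radius $R$ and length
$\tau$} at $y$ is a holomorphic map $\Phi:P\to\C^{k+1}$ with $\Phi(0)=y$ and
$$
\Phi_{k+1}=y_{k+1}+\tau x,\qquad \|G\|\le2R^2,\qquad
G_{i\bar j}(\zeta,0)=R^2\delta_{ij}\quad(i\le k+1,\ j\le k).
$$
Thus a box may be degenerate in its last direction.

The function $\partial_{\bar\zeta'_j}\varphi_\lambda(z,\Phi(\zeta'))|_{\zeta'=0}$
is a polynomial in $z$. So in both cases the condition on $G(\zeta,0)$ makes
$\Phi$ a branch of the inverse of a polynomial map $\Xi$ of bounded degree,
determined by $\varphi_\lambda$, $y$ and $\Phi'(0)$. In particular $\Phi$ is
injective and algebraic of bounded degree. The image of a chart is the
component of $\Xi^{-1}(\B)$ that contains $y$. Therefore the existence of a
chart is a semialgebraic condition on $(\phi,y,\lambda,R)$. These are the normal
coordinates of Bochner and Calabi \cite{calabi}. Restricting and rescaling a
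chart gives charts of all smaller radii.

\begin{Lemma}\label{renorm}
Let $A\ge2$.

{\rm(a)} If $\Phi:\B^k\to\C^k$ is holomorphic, $\|G\|\le AR^2$ and
$G(0,0)\ge R^2/A$, then there is a chart of radius $A^{-C}R$ at $\Phi(0)$ with
image in $\Phi(\frac12\B)$.

{\rm(b)} Let $\Phi:P\to\C^{k+1}$ be holomorphic with
$\Phi_{k+1}=y_{k+1}+\tau x$ and $\|G\|\le AR^2$, and let the upper left
$k\times k$ block of $G(0,0)$ be at least $R^2/A$. Then there is a box
$\Phi\circ\Theta$ at $\Phi(0)$ of radius $A^{-C}R$ and length $A^{-2C}\tau$,
with $\Theta(P)\subset\frac12P$ and $\Theta(\frac12P)\supset A^{-3C}P$.
\end{Lemma}

\begin{proof}
We prove (b); for (a) omit the variable $x$. Assume $R=1$, and make the block
equal to $I$ by a linear change of $w$. Define $\xi_j$, $j\le k$, by
$\xi_j(0)=0$ and $d\xi_j=\sum_iG_{i\bar j}(\zeta,0)\,d\zeta_i$. By the Cauchy
estimates and the inverse function theorem, $(\xi,x)$ are coordinates on a ball
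of radius $A^{-C_1}$, and the change of variables and its inverse have
derivatives at most $A^{C_1}$. In these coordinates
$G_{i\bar j}(\cdot,0)=\delta_{ij}$ for $j\le k$. Restrict to $|\xi|<s$,
$|x|<s^2$ and rescale. The new matrix is
$s^2\bigl(\operatorname{diag}(I,0)+O(A^{C_2}s)\bigr)$, so $s=A^{-C}$ will do.
\end{proof}

Let $\iota_k(y,\lambda)$ be the number of eigenvalues not exceeding $\lambda$
of the upper left $k\times k$ block of $\phi''(y)$. For a $\lambda$-chart or a
$\lambda$-box, $\iota_k(\Phi(\zeta),s\lambda)\ge j$ means that
\begin{equation}\label{flatdir}
G(\zeta,\zeta)[\xi]\le(1+s)\lambda|\Phi'(\zeta)\xi|^2
\end{equation}
on a $j$-dimensional subspace of $\C^k$. By (\ref{deriv}) and the Cauchy
estimates there is a constant $0<c_0\le1/10$ such that
\begin{equation}\label{iota}
\iota_k(\Phi(\zeta),2\lambda)\ge\iota_k(\Phi(0),\lambda),\qquad|\zeta|\le c_0 .
\end{equation}
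We call $\Phi(c_0\B)$ the {\it core} of a chart. The {\it half} of a chart is
$\Phi(\frac12\B)$, and the half of a box is $\Phi(\frac12P)$. We record three
facts about $\lambda$-charts of radius $R$.

\smallskip
(C1) The core and the half have $\MA(\varphi_\lambda)$-mass comparable to
$R^{2k}$.

(C2) For $\Lambda\ge2$, every point of the half has a $\Lambda\lambda$-chart of
radius $\Lambda^{-C}R$. This follows from (\ref{deriv}) and Lemma \ref{renorm}.

(C3) A family of such charts with centers in a bounded set contains finitely
many whose cores are disjoint and whose halves cover all the centers. Indeed,
take a maximal subfamily with disjoint cores; it is finite by (C1). If two cores
meet, the centers are joined by a path of length less than $R/4$ in the metric
$\varphi_\lambda''$, and such a path cannot leave either half.
\smallskip

The next lemma concerns the foliation of Bedford and Kalka \cite{bk}. It is an
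algebraic relative of the theorem of Burns \cite{burns} on foliations with
parabolic leaves. Our leaves have punctures, so they may be hyperbolic.

\begin{Lemma}\label{liouville}
Let $\Psi(\zeta,\zeta')=\overline{\Psi(\zeta',\zeta)}$ be holomorphic and
algebraic in $(\zeta,\bar\zeta')$ on $P\times P$, with $\Psi(\zeta,0)=0$, and
let $G_{i\bar j}=\partial_{\zeta_i}\partial_{\bar\zeta_j'}\Psi$. Assume that
$G_{i\bar j}(\zeta,0)=\delta_{ij}$ for $j\le k$, and that
$\det G(\zeta,\zeta)=0$ near $0$. Assume also that, for some polynomial
$\Delta\ne0$, $\Psi$ continues analytically along all paths in
$\Omega\times\Omega$, where $\Omega=\{\Delta\ne0\}\subset\C^{k+1}$. Then $\Psi$
does not depend on $x$ or $x'$.
\end{Lemma}

\begin{proof}
The case $k=0$ is clear, so let $k\ge1$. Near $0$ the closed form
$\omega=i\sum G_{j\bar l}(\zeta,\zeta)\,d\zeta_j\wedge d\bar\zeta_l$ has rank
$k$, and its kernel is spanned by a $(1,0)$ field $X$ with $Xx=1$. The kernel is
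integrable, its leaves are holomorphic graphs over the $x$-axis, and the holonomy
preserves $\omega$. Barred subscripts on $\Psi$ will denote derivatives in the
second argument. If $\Gamma(x)$ parametrizes a leaf, then
$\frac d{dx}\Psi_{\bar j}(\Gamma(x),\Gamma(x'))$ vanishes for $x=x'$, and hence
identically. Thus
\begin{equation}\label{leaf}
\Psi_{\bar j}(\zeta,p')=\Psi_{\bar j}(p',p')
\quad\hbox{for $\zeta$ on the leaf through $p'$.}
\end{equation}
This relation is preserved by changes of coordinates and by adding to $\Psi$
functions of one argument only.

Fix $p\in\Omega$ near $0$, with last coordinate $x_0$, and renormalize $\Psi$ so
that $\Psi(\cdot,p)=\Psi(p,\cdot)=0$. As in Lemma \ref{renorm}, choose algebraic
coordinates $(\xi,x)$ near $p$ in which $\Psi_{\bar\xi_j}(\cdot,p)=\xi_j$. By
(\ref{leaf}) the leaf through $p$ is $\{\xi=0\}$. Put
$$
Z_{jl}(x)=\Psi_{\bar\xi_j\bar\xi_l}\bigl((0,x),p\bigr),\qquad
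h(x)=\det\Psi_{\xi\bar\xi}\bigl((0,x),(0,x)\bigr).
$$
The matrix $Z$ is symmetric and holomorphic, $Z(x_0)=0$ and $h(x_0)=1$. We
linearize (\ref{leaf}) with $p'=(\xi',x_0)$ and $\zeta=(\xi,x)$, and find that
the holonomy from $x_0$ to $x$ has differential
$\xi'\mapsto\xi'-Z(x)\bar\xi'$. Since the holonomy preserves $\omega^k$,
\begin{equation}\label{ident}
h(x)\det\bigl(I-Z(x)Z(x)^*\bigr)=1 .
\end{equation}

In the original coordinates the leaf is the graph of an algebraic function of
$x$. The restrictions of $\Delta$ and $\det(\partial\xi/\partial w)$ to it are
nonzero algebraic functions. Hence there is a finite set $S\subset\C$ such
that, along any path in $\C\setminus S$, the leaf continues inside $\Omega$ and
$(\xi,x)$ remain coordinates. Then $Z$ and $h$ also continue, and (\ref{ident})
persists. So $1$ is never an eigenvalue of $ZZ^*$, and by continuity $\|Z\|<1$
on every branch. An algebraic function with all branches bounded is constant.
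Therefore $Z=0$.

Write $X=\partial_x+\sum\beta_j\partial_{\xi_j}$, so that
$\sum_j\beta_j\Psi_{\xi_j\bar\xi_l}=-\Psi_{x\bar\xi_l}$ on the diagonal. Then
$\beta=0$ on $\{\xi=0\}$, and $\partial_{\bar\xi}\beta(p)=-Z'(x_0)=0$. Thus
$\db X(p)=0$. As $p$ was arbitrary, $X$ is holomorphic near $0$. In the original
coordinates, $\sum_iX_i(\zeta)G_{i\bar j}(\zeta,\zeta')$ is now holomorphic in
$(\zeta,\bar\zeta')$ and vanishes on the diagonal, so it vanishes identically.
Setting $\zeta'=0$ gives $X=\partial_x$. Hence
$\partial_x\Psi(\zeta,\zeta')=\partial_x\Psi(\zeta,0)=0$, and symmetry finishes
the proof.
\end{proof}

We can now show that a degenerate box can be replaced by a much longer one at
little expense.

\begin{Lemma}\label{step}
For every $0<\gamma<1$ there is $\delta>0$, depending only on $k$, $D$ and
$\gamma$, with the following property. Let $\Phi$ be a $\lambda$-box of radius
$R$ and length $\tau$ at $y$. Then either $G(\zeta,\zeta)\ge\delta R^2$ for some
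$|\zeta|\le c_0$, or there are $L\ge2^{1/\gamma}$ and a $2\lambda$-box
$\tilde\Phi$ of length $L\tau$ at a point $\tilde y$ such that:
\begin{enumerate}
\item[(i)] its radius lies in $[L^{-\gamma}R,R]$, and
$\iota_k(\tilde y,2\lambda)\ge\iota_k(y,\lambda)$;
\item[(ii)] $|\tilde y-y|\le R\lambda^{-1/2}$ and
$|\tilde y_{k+1}-y_{k+1}|\le L^{1+\gamma}\tau$;
\item[(iii)] if $f\ge0$ is continuous on $\C^{k+1}$ and $\varphi_\lambda-f$ is
plurisubharmonic, then the infima of $f+R^2$ over the halves of $\Phi$ and of
$\tilde\Phi$ have ratio in $[L^{-\gamma},L^\gamma]$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Otherwise there are weights $\phi_i$ and boxes $\Phi_i$, with data
$\lambda_i,R_i,\tau_i,y_i$, for which both alternatives fail with $\delta=1/i$.
Let $\Psi_i$ be the function on $P\times P$ that vanishes when either argument
is $0$ and has mixed derivatives $R_i^{-2}G$. Let
$Y_i=\lambda_i^{1/2}(\Phi_i-y_i)/R_i$. Then $|\Psi_i|\le4$ and
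$\|Y_i'\|\le\sqrt2$, and all these functions are algebraic of bounded degree.

Let $\Delta_i$ be the product of the leading coefficients and discriminants of
the minimal polynomials of the components of $\Phi_i$. Then $\Phi_i$ continues
along all paths in $\{\Delta_i\ne0\}$ with at most $d$ branches, where $d$ and
$\deg\Delta_i$ are bounded. We normalize and pass to a subsequence so that
$\Delta_i\to\Delta\ne0$. Let $\tilde\Omega$ be the universal cover of
$\Omega=\{\Delta\ne0\}$. By Lemma \ref{normal} we may assume that
$\Psi_i\to\Psi$ and $Y_i\to Y$ locally uniformly, both when the arguments lie in
$P$ and when they lie in $\tilde\Omega$. Since the first alternative fails,
$\Psi$ satisfies the hypotheses of Lemma \ref{liouville}. So $\Psi$ does not
depend on $x$ or $x'$. Neither does $Y$, because
$|\partial_xY|^2\le\Psi_{x\bar x}$ on the diagonal.

Choose $(w_0,x_0)\in\Omega$ so that the leading coefficient of $\Delta$ in $x$
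does not vanish at $w_0$. We take it so close to $0$ that $Y$, $Y'$ and
$\Psi_{w\bar w}$ differ there by less than $1/100$ from their values at $0$.
There are a small ball $B'=B(w_0,3r)$ and $s_0>1$ such that
$\overline{B'}\times\{|x|\ge s_0\}\subset\Omega$. Shrinking $B'$, we also find a
path from $x_0$ to $2s_0$ whose product with $\overline{B'}$ lies in $\Omega$.

Fix a large $s$. For large $i$, continuation along this path makes $\Phi_i$
single valued on $B'\times\Sigma$, where $\Sigma$ is the $d!$-fold cover of
$\{s_0<|x|<4s\}$. On this set $\Psi_i$ and $Y_i$ converge uniformly to
$\Psi(w,w')$ and $Y(w)$. Hence Lemma \ref{renorm}(b) applies to
$$
(w,x)\mapsto\Phi_i\bigl(w_0+rw,\ s(1+x/4)\bigr),
$$
with parameter $2\lambda_i$ and with $A$ independent of $s$. We obtain a box
$\tilde\Phi_i$ of radius $c_1R_i$ and length $L\tau_i$, where $L=c_2s$ and
$c_1,c_2$ are independent of $s$. If $s$ is large, (i) and (ii) hold for large
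$i$. For the assertion about $\iota_k$ we use (\ref{flatdir}) and the choice of
$w_0$.

Let $f$ be as in (iii). The function
$U=R_i^{-2}f\circ\Phi_i-\Psi_i(\zeta,\zeta)+6$ is plurisuperharmonic. For large
$i$ it is comparable to $1+R_i^{-2}f\circ\Phi_i$ on $P$, near $B'$ times the
path, and on $B'\times\Sigma$. By the weak Harnack inequality, the infima of a
positive plurisuperharmonic function over two fixed relatively compact open
subsets of a connected manifold are comparable. Put $B''=B(w_0,2r)$. Then
$\inf_{P/2}U$ is comparable to the infimum over the part of $B''\times\Sigma$
where $2s_0<|x|<3s_0$. After scaling $x$ by $s$, the infimum that corresponds
to the half of $\tilde\Phi_i$ is comparable to the infimum over the part where
$s/2<|x|<2s$. The constants do not depend on $s$. Finally, the infima over these
two parts are within a factor $C\log s$ of each other, as we see by comparing
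$U(w,\cdot)$ with $\log(4s/|x|)$ and with $\log(|x|/s_0)$. Since
$C\log s\le(c_2s)^\gamma$ for large $s$, the second alternative holds for large
$i$. This is a contradiction.
\end{proof}

\section{Local estimates}

Throughout this section $\phi$ is a plurisubharmonic polynomial on $\C^n$ of
degree at most $D$, with coefficients bounded by $t^K$, and $B_s=B(0,st)$.
Constants $C$ depend only on $n$, $D$ and $K$. All statements hold when $t$ is
large in terms of $n,D,K$ and of the small exponents that appear. We fix
$r=t^{-K_0}$, with $K_0=K_0(n,D,K)\ge3$ so large that the first and second
derivatives of $\varphi_\lambda$ are at most $t^{-2}r^{-1}$ on $B_{10}$ for
$\lambda\le t^3$.

A {\it $k$-slice} is a set on which $z_{k+1},\dots,z_n$ are constant. We write
$y\in\cR_k^j(\lambda,R)$ if $\iota_k(y,\lambda)\ge j$ and the restriction of
$\phi$ to the $k$-slice through $y$ has a $\lambda$-chart of radius $R$ at $y$.
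We put $\cR^0_0=\C^n$. By (\ref{iota}) and (C2),
\begin{equation}\label{core}
\hbox{the core of such a chart lies in }\cR_k^j(2\lambda,cR).
\end{equation}
We fix a large constant $R_*$, to be specified in Section 5, and set
$$
\cG_\lambda=\cR^q_n(\lambda,R_*).
$$

Let $1\le\lambda\le t^2$ and $1\le R\le t^{1/4}$. Two points $y,y'$ of a slice
are {\it $H$-related} for the parameters $(\lambda,R)$ if
$$
H^{-1}\le\frac{f(y)+R^2}{f(y')+R^2}\le H
$$
for every $f\ge0$ on the slice such that $\varphi_\lambda-f$ is plurisubharmonic
and $f$ is $r^{-3}$-Lipschitz. The constants $H$ multiply along chains. The
relation persists if we decrease $\lambda$, increase $R$ or pass to a larger
slice.

\begin{Lemma}\label{harnack}
Two points in the half of a $\lambda'$-chart or $\lambda'$-box of radius at most
$R$, where $\lambda'\ge\lambda$, are $(C\log t)$-related for $(\lambda,R)$.
\end{Lemma}

\begin{proof}
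As in the proof of Lemma \ref{step}, $f\circ\Phi+R^2$ is comparable to a
positive plurisuperharmonic function. It changes by at most a factor $2$ within
distance $r^4$ of either point. Now compare with a Green function on the complex
line through the two points.
\end{proof}

\begin{Proposition}\label{transport}
Let $\gamma>0$ be small, let $k<n$, and let $y\in B_4\cap\cR_k^j(\lambda,R)$.
Then there are $\tau>0$ and a point $y'$ in the $(k+1)$-slice through $y$ such
that:
\begin{enumerate}
\item[(a)] $y'\in\cR^j_{k+1}(t^\gamma\lambda,t^{-C\gamma}R)$, and
$|z_{k+1}-y_{k+1}|\le t^\gamma\tau$ on the corresponding chart;
\item[(b)] $y$ and $y'$ are $t^\gamma$-related for $(\lambda,R)$, and
$|y-y'|\le t^\gamma R\lambda^{-1/2}$;
\item[(c)] if $\Lambda\ge1$ and $\lambda\tau^2\ge R^2/\Lambda$, then
$\iota_{k+1}(y',C\Lambda t^\gamma\lambda)\ge j+1$.
\end{enumerate}
\end{Proposition}

\begin{proof}
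Let $\Phi_0$ be the chart at $y$. Lemma \ref{renorm}(b) applies with $A=2$ to
the map $(\Phi_0(w),y_{k+1}+t^{-C}x)$, and gives a box of radius $cR$ and length
at least $t^{-C}$. We apply Lemma \ref{step} repeatedly, with exponent
$\gamma'=\gamma/C'$ for a large constant $C'$. By (\ref{deriv}) all the lengths
are at most $2R$, so the product of the numbers $L$ is at most $t^C$. The process
therefore stops after $N$ steps, where $2^N\le t^{C\gamma'}$.

Let $\Phi$ be the last box and $\tau$ its length. Its radius is at least
$t^{-C\gamma'}R$. Let $y'=\Phi(\zeta)$ be the point given by the first
alternative of Lemma \ref{step}. Lemma \ref{renorm}(a), applied around $\zeta$
with parameter $t^\gamma\lambda$, gives the chart in (a). By (i) and
(\ref{iota}) we have $\iota_k(y',t^\gamma\lambda)\ge j$, and
$\iota_{k+1}\ge\iota_k$. The two bounds on distances follow by summing (ii),
since the lengths grow geometrically. The relation in (b) follows from (iii),
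together with Lemma \ref{harnack} for the first and last boxes.

For (c), let $e=\tau^{-1}\partial_x\Phi(\zeta)$. Its last coordinate is $1$, and
$\varphi_\lambda''(y')[e]\le2R^2/\tau^2\le2\Lambda\lambda$. In particular
$|e|^2\le2\Lambda$. Let $E\subset\C^k$ be a $j$-dimensional subspace on which
$\phi''(y')\le t^\gamma\lambda$. A unit vector $se+\xi$ with $\xi\in E$ has
$|s|\le1$ and $|\xi|^2\le C\Lambda$. Hence
$\phi''(y')\le C\Lambda t^\gamma\lambda$ on $E+\C e$.
\end{proof}

We next show that the points related to a given point form a set of small mass.

\begin{Lemma}\label{capacity}
Let $x\in B_4$, and let $\cB$ be the set of points of the $k$-slice through $x$
that are $H$-related to $x$ for $(\lambda,R)$. Let $R^2\le A\le t/(3H)$. Then
$\cB\subset B(x,t)$. Moreover, let $f\ge0$ be such that $\varphi_\lambda-f$ is
plurisubharmonic on the ball $B(x,2t)$ of the slice.
\begin{enumerate}
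\item[(a)] If $f$ is continuous and $f\le A$, then
$\MA(\varphi_\lambda-f)(\cB)\le C(HA)^k$.
\item[(b)] If $f\ge3HA$ on $B(x,r)$, then $f>A$ on $\cB$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $\chi$ be a radially decreasing cutoff supported in $\B$, with $\chi(0)=1$.
Apply Lemma \ref{obst} on the slice with $\theta=0$ and
$$
\psi=\varphi_\lambda-3HA\,\chi\Bigl(\frac{z-x}r\Bigr),\qquad
u_0=\varphi_\lambda-3HA\,\chi\Bigl(\frac{z-x}t\Bigr).
$$
The function $g=\varphi_\lambda-u\ge0$ is supported in $B(x,t)$, where
$|D^2u|\le CHA\,r^{-2}$. Thus $g$ is $r^{-3}$-Lipschitz. Since $g(x)\ge3HA$, we
get $g>A$ on $\cB$. On $\{g>0\}\setminus B(x,r)$ we have $u<\psi$, and so
$\det u''=0$ almost everywhere. Hence $\MA(u)(\{g>0\})\le C(HA)^k$. Part (a)
follows from the comparison principle on $\{g>f\}$. In (b), the function
$\max(u,\varphi_\lambda-f)$ extends to a competitor for $u$, so $f\ge g$.
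\end{proof}

We now introduce the main obstacle problem. Let $1\le\lambda\le t$. Fix a smooth
convex function $\vartheta$ that vanishes on $\B$ and satisfies
$\vartheta\ge|z|^2-4$, with equality for $|z|\ge3$. Apply Lemma \ref{obst} on
$\C^n$ with
$$
\theta=5q\lambda,\qquad\psi=\varphi_\lambda+5\lambda t^2\vartheta(z/t),\qquad
u_0=\varphi_\lambda+5\lambda(|z|^2-4t^2),
$$
and put
$$
v=\psi-u,\qquad W(a)=\int_{\{v>a\}}\det\varphi_\lambda''\,dm .
$$
Then $v\ge0$ vanishes outside $B_3$ and is $r^{-3}$-Lipschitz, and
$W(0)\le t^C$. With $\lambda_*=C\lambda$ we have
$\varphi_\lambda''\le\psi''\le\varphi_{\lambda_*}''$. In particular
$\varphi_{\lambda_*}-v$ is plurisubharmonic.

\begin{Lemma}\label{cover}
Let $0\le k\le n$, $a\le t^{1/2}$ and
$t^{C\gamma}\le R^2\le t^{-(3n+3)\gamma}a$. Every $k$-slice $S$ contains points
$x_1,\dots,x_J\in B_4$ with the following properties. Each $y\in S\cap\{v>a\}$
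is $t^{(k+1)\gamma}$-related for $(\lambda_*,R)$ to some $x_i$ with
$|y-x_i|\le t^{2\gamma}R\lambda^{-1/2}$. Moreover,
$$
JR^{2k}\le t^{C\gamma}\int_{S\cap E}\Det_k\varphi_\lambda'',\qquad
E=\{v>t^{-3k\gamma}a\}\cap\cR_k^0(2t^{k\gamma}\lambda_*,t^{-C\gamma}R).
$$
\end{Lemma}

\begin{proof}
For $k=0$ the slice is a point and there is nothing to prove. Otherwise apply
Proposition \ref{transport} $k$ times to each $y$, starting from
$\cR_0^0(\lambda_*,R)$. Choose the $x_i$ among the final points by (C3), and use
Lemma \ref{harnack}. Taking $f=v$ in the definition of the relation, we see that
$v+R^2\ge t^{-(k+1)\gamma}a$ on the cores. By (\ref{core}) the cores lie in $E$,
and (C1) gives the bound on $J$.
\end{proof}

\begin{Proposition}\label{mass}
For $0<\eps<1/10$ there is $\lambda'\in[\lambda,t^\eps\lambda]$ such that
$$
W(t^\eps)\le t^\eps\int_{\cG_{\lambda'}\cap B_3}\det\varphi_{\lambda'}''\,dm .
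$$
\end{Proposition}

\begin{proof}
Put $l=n-q$. We use exponents $\gamma\ll\eta_l\ll\dots\ll\eta_{n-1}\ll\eps$, to
be fixed at the end. Let $t^{\eps/2}\le a\le t^\eps$,
$R^2=t^{-(3n+3)\gamma}a$ and $a_k=t^{-3k\gamma}a$. We start from
$\lambda_l=2t^{l\gamma}\lambda_*$ and $R_l=t^{-C\gamma}R$, as in Lemma
\ref{cover}, and define
$$
\Lambda_k=t^{\eta_k},\qquad\lambda_{k+1}=C\Lambda_kt^\gamma\lambda_k,\qquad
R_{k+1}=\Lambda_k^{-C}R_k .
$$
For $l\le k\le n$ put
$$
E_k=\{v>a_k\}\cap\cR_k^{k-l}(\lambda_k,R_k),\qquad
I_k=\lambda_k^{n-k}\int_{E_k}\Det_k\varphi_{\lambda_k}''\,dm .
$$

We first claim that
\begin{equation}\label{first}
W(a)\le t^{C\gamma}I_l .
\end{equation}
By the comparison principle,
$W(a)\le\int_{\{v>a\}}\det\psi''\,dm\le\int_{\{v>a\}}\det u''\,dm$. By Lemma
\ref{obst}, at almost every point of this set either $\det u''=0$ or $u''$ has
$q$ eigenvalues not exceeding $5q\lambda$. So $\det u''$ is at most $C\lambda^q$
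times the sum of the principal minors of order $l$. After a permutation of the
coordinates, which does not affect the sets $\cG_{\lambda'}$, we get
$$
W(a)\le C\lambda^q\int_{\{v>a\}}\Det_lu''\,dm .
$$
For $l=0$ this gives (\ref{first}). Otherwise let $S$ be an $l$-slice and
$f=\min(v,2a)$. The plurisubharmonic functions $u$ and $\psi-f$ agree outside a
compact subset of $\{v>a\}$. So, by Lemmas \ref{cover} and \ref{capacity}(a),
$$
\int_{S\cap\{v>a\}}\Det_lu''\le\MA(\varphi_{\lambda_*}-f)(S\cap\{v>a\})
\le t^{C\gamma}Ja^l\le t^{C\gamma}\int_{S\cap E_l}\Det_l\varphi_\lambda''.
$$
Integrating over the slices proves (\ref{first}).

Next we claim that, for $l\le k<n$,
\begin{equation}\label{second}
I_k\le\Lambda_k^CI_{k+1}
+t^{C\gamma}\Lambda_k^{-1}(\lambda_k/\lambda)^n\,W(a_{k+1}).
\end{equation}
Let $S$ be a $(k+1)$-slice, and apply Proposition \ref{transport} to every
$y\in S\cap E_k$. Put $\tau_0^2=R_k^2/(\Lambda_k\lambda_k)$. We call $y$
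{\it long} if $\tau\ge\tau_0$, and {\it short} otherwise. Let $\cB(x)$ be the set
of points of $S$ that are $t^{2\gamma}$-related to $x$ for $(\lambda_k,R_k)$.
Since $R_k^2\le a_{k+1}$, we have $v>a_{k+1}$ on $\cB(y)$. By Lemma
\ref{harnack}, this applies to the halves of the charts at $y'$ used below.

If $y$ is long, then $y'\in\cR^{k+1-l}_{k+1}(\lambda_{k+1}/2,\Lambda_k^{-C}R_k)$
by (a), (c) and (C2). We apply (C3) to these charts and obtain $J_1$ points
$x_i$ such that the sets $\cB(x_i)$ cover the long points. The cores lie in
$E_{k+1}$ by (\ref{core}), if the constant in the definition of $R_{k+1}$ is
large enough. By (\ref{schur}), Lemma \ref{capacity}(a) with $f=0$, and (C1),
$$
\sum_i\lambda_k\int_{\cB(x_i)}\Det_k\varphi_{\lambda_k}''
\le t^{C\gamma}J_1R_k^{2k+2}
\le\Lambda_k^C\int_{S\cap E_{k+1}}\Det_{k+1}\varphi_{\lambda_{k+1}}''.
$$

For the short points we apply (C3) to the charts in (a), and obtain $J_2$ points
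$x_i$. With $\tau_1=3t^\gamma\tau_0$, the short points are covered by the sets
$$
\cB_i=\cB(x_i)\cap\{|z_{k+1}-x_{i,k+1}|\le\tau_1\}.
$$
The function
$f=R_k^2\bigl(C\log t-\log(\tau_1^2+|z_{k+1}-x_{i,k+1}|^2)\bigr)$ lies between
$0$ and $CR_k^2\log t$ on $B(x_i,2t)$. On $\cB_i$ it satisfies
$$
\Det_{k+1}(\varphi_{\lambda_k}-f)''\ge\frac{R_k^2}{4\tau_1^2}
\Det_k\varphi_{\lambda_k}''
=\frac{\Lambda_k\lambda_k}{36\,t^{2\gamma}}\Det_k\varphi_{\lambda_k}''.
$$
Thus Lemma \ref{capacity}(a) and (C1) give
$$
\sum_i\lambda_k\int_{\cB_i}\Det_k\varphi_{\lambda_k}''
\le\frac{t^{C\gamma}}{\Lambda_k}J_2R_k^{2k+2}
\le\frac{t^{C\gamma}}{\Lambda_k}\int_{S\cap\{v>a_{k+1}\}}
\Det_{k+1}\varphi_{\lambda_k}''.
$$
The sum of the two estimates bounds
$\lambda_k\int_{S\cap E_k}\Det_k\varphi_{\lambda_k}''$. We multiply by
$\lambda_k^{n-k-1}$, integrate over the slices and use (\ref{schur}). This gives
(\ref{second}).

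Now take $\eta_k=C_1^{k-l}\eta$, with $C_1$ a large constant, and let $\gamma$
be small compared with $\eta$. When we combine (\ref{first}) and (\ref{second}),
the term with $W(a_{k+1})$ has coefficient at most
$\Lambda_k^{-1}(t^\gamma\Lambda_l\cdots\Lambda_{k-1})^C\le t^{-3\eta/4}$. Fix
$\eta$ so small that $\lambda_n\le t^\eps\lambda$, that $R_n\ge t^{\eps/8}$, and
that the coefficient of $I_n$ is at most $t^{\eps/3}$. The number
$\lambda'=\lambda_n$ does not depend on $a$, and
$E_n\subset\cG_{\lambda'}\cap B_3$. If $V$ denotes the integral in the
statement, then
$$
W(a)\le t^{\eps/3}V+t^{-\eta/2}W(t^{-3n\gamma}a),\qquad
t^{\eps/2}\le a\le t^\eps .
$$
Choose $N$ so that $t^{-N\eta/2}W(0)\le r^{7n}$, and then $\gamma$ so that
$3n\gamma N<\eps/3$. Iterating $N$ times, we obtain
$W(t^\eps/2)\le t^{\eps/2}V+r^{7n}$. If $W(t^\eps)>0$, then $\{v>t^\eps/2\}$
contains a ball of radius $r^3$. In that case $W(t^\eps/2)\ge cr^{6n}$, and the
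last term can be absorbed.
\end{proof}

\begin{Proposition}\label{local}
Let $\eps>0$ and $1\le\mu\le t^{1/2}$. There is $\lambda'\in[\mu,t^\eps\mu]$
such that, with $V=\int_{\cG_{\lambda'}\cap B_3}\det\varphi_{\lambda'}''\,dm$:
\begin{enumerate}
\item[(a)] $Q(\alpha)\ge\mu\|\alpha\|^2$ on a subspace of codimension at most
$t^\eps V$ of the test forms supported in $B_1$;
\item[(b)] the points of $B_{1/2}$ that are centers of analytic $q$-balls of
radius $\mu^{-1/2}$ and cost less than $2$ form an open set of
$\MA(\varphi_\mu)$-mass at most $t^\eps V$.
\end{enumerate}
\end{Proposition}

\begin{proof}
We may assume that $\eps$ is small, and it suffices to prove the statement with
$C\eps$ in place of $\eps$. Take $\lambda=t^{3\eps}\mu$ in the definition of
$v$. By Proposition \ref{mass}, it is enough to bound the codimension and the
mass by $t^{C\eps}W(t^\eps)$. Note that $\phi-v=u-\lambda|z|^2$ on $B_1$.

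Let $F$ be an analytic ball as in (b). The trace of the Levi form of $u\circ F$
is at least $5q\lambda/\mu$, and that of $\lambda|F|^2$ is at most
$4q\lambda/\mu$. So $(\phi-v)\circ F-(\lambda/\mu)|\zeta|^2$ is subharmonic. As
$v\ge0$, the mean value inequality gives $v(F(0))\ge\lambda/\mu-2>t^\eps$. This
proves (b).

For (a), put $a=t^{2\eps}$. On $B_1$ we have
$-v''[\alpha]\ge4q\lambda|\alpha|^2-\phi''[\alpha]$. Lemma \ref{kmh} with
$b=-v/a$ therefore gives
\begin{equation}\label{shallow}
\int_{\{v\le a\}}|\alpha|^2e^{-2\phi}dm\le\frac{Ca}\lambda\,Q(\alpha).
\end{equation}
Let $x_1,\dots,x_J$ be given by Lemma \ref{cover} with $k=n$, $R^2=t^\eps$ and
$\gamma$ small. Then $J\le W(t^\eps)$, and every point of $\{v>a\}$ is
$t^{\eps/2}$-related to some $x_i$ at distance at most $t^\eps\lambda^{-1/2}$.

Tile $\C^n$ by cubes $\Pi$ of side $\lambda^{-1/2}$ and center $z_\Pi$. Put
$\phi_\Pi=\phi+\lambda|z-z_\Pi|^2$, and let $h_\Pi$ be obtained by projecting
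the coefficients of $\alpha$ onto the entire functions in $L^2(e^{-2\phi_\Pi})$.
The sum $\sum_\Pi e^{-2\lambda|z-z_\Pi|^2}$ is bounded, so Theorem \ref{hor} and
Lemma \ref{kmh} give
\begin{equation}\label{approx}
\sum_\Pi\int_\Pi|\alpha-h_\Pi|^2e^{-2\phi}dm\le\frac C\lambda\,Q(\alpha).
\end{equation}
We require that $h_\Pi$ vanish to order at least $t^{2\eps}$ at $x_i$ whenever
$\Pi$ is within distance $t^\eps\lambda^{-1/2}$ of $x_i$. These are at most
$t^{C\eps}J$ linear conditions on $\alpha$.

Assume that they hold and that $\|\alpha\|=1$. For such a pair $(\Pi,i)$, the
function $f=\phi_\Pi-\log|h_\Pi|+C\log t$ is nonnegative on $B(x_i,2t)$, by the
mean value inequality on balls of radius $r$. Also $\varphi_{\lambda_*}-f$ is
plurisubharmonic, unless $h_\Pi=0$. The Schwarz lemma on $B(x_i,3r)$ gives
$f\ge t^{2\eps}-1$ on $B(x_i,r)$. By Lemma \ref{capacity}(b), $f>t^\eps$ at all
points that are $t^{\eps/2}$-related to $x_i$. Hence
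$$
|h_\Pi|e^{-\phi}\le t^C\exp(-t^\eps)\quad\hbox{on }\Pi\cap\{v>a\}
$$
for every $\Pi$. Together with (\ref{shallow}) and (\ref{approx}), this yields
$Q(\alpha)\ge c\lambda/a\ge\mu$.
\end{proof}

\section{The canonical solution to $\db$ on $(0,q)$-forms}

We begin with a converse to Proposition \ref{local} that has no loss. Here
$\phi$ is any plurisubharmonic polynomial and $\lambda>0$.

\begin{Proposition}\label{lower}
If $R_*$ is large enough, the following holds with constants depending only on
$n$ and $D$.
\begin{enumerate}
\item[(a)] Let $x_1,\dots,x_J\in\cG_\lambda$ have $\lambda$-charts of radius
$R_*$ with disjoint cores, and let $U=\bigcup B(x_i,C\lambda^{-1/2})$. There is
a space of $\db$-closed $(0,q)$-forms $\eta$, of dimension at least $cJ$, on
which
$$
Q(\eta)+\lambda\|\eta\|^2\le C\lambda\int_U|\eta|^2e^{-2\phi}dm .
$$
\item[(b)] Each point of these cores is the center of an analytic $q$-ball of
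radius $c\lambda^{-1/2}$ and cost less than $1/2$.
\end{enumerate}
\end{Proposition}

\begin{proof}
By a dilation we may assume that $\lambda=1$. Let $\Phi_i$ be the charts. By
(\ref{flatdir}), $\Phi_i'(0)$ has $q$ singular values that are at least
$R_*/\sqrt2$. So some $q\times q$ minor $d_i(\zeta)$ of $\Phi_i'(\zeta)$
satisfies $|d_i|\ge c$ on a fixed ball $c_1\B\subset c_0\B$. After discarding
all but a fixed fraction of the points, we may assume that these minors involve
the same coordinates, say $z_1,\dots,z_q$. We may also assume that the $x_i$ lie
in unit balls $B(e,1)$ whose centers $e$ are at least $10R_*$ apart.

If $x_i\in B(e,1)$, then $\Phi_i(\B)\subset B(e,3R_*)$ and
$(\phi+|z-e|^2)\circ\Phi_i=\operatorname{Re}p_i+O(1)$ with $p_i$ holomorphic.
Put $\sigma_i=e^{-p_i}\det\Phi_i'$. Given numbers $b=(b_i)$, we claim that there
are entire functions $h_e$, depending linearly on $b$, such that
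$$
\sigma_i(0)h_e(x_i)=b_i\ \hbox{ for }x_i\in B(e,1),\qquad
\sum_e\int|h_e|^2e^{-2\phi-2|z-e|^2}dm\le C|b|^2 .
$$
Let $\chi$ be a radial cutoff supported in $c_0\B$ and equal to $1$ near $0$.
Start from the function that equals $b_i\chi/\sigma_i$ in the chart $\Phi_i$,
and correct it by Theorem \ref{hor}. As weight use $\phi+|z-e|^2$, plus
$n\chi(\zeta)\log|\zeta|$ in each chart. Its Levi form is at least
$\varphi_1''/2$ if $R_*$ is large, and its singularities force the correction to
vanish at the $x_i$. This proves the claim.

Let $\chi_e$ be a cutoff supported in $B(e,4R_*)$ and equal to $1$ on
$B(e,3R_*)$. Set
$$
\alpha=\db\Bigl(\sum_e\chi_eh_e\,(\bar z_1-\bar e_1)\,
d\bar z_2\wedge\dots\wedge d\bar z_q\Bigr),\qquad\eta=(\Box_q+1)^{-1}\alpha .
$$
Then $\|\alpha\|\le C|b|$, the form $\eta$ is closed, and
$\alpha=\db\db^*\eta+\eta$. On the charts
$\alpha=h_e\,d\bar z_1\wedge\dots\wedge d\bar z_q$. Hence one coefficient of
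$$
\db(\sigma_i\Phi_i^*\db^*\eta)+\sigma_i\Phi_i^*\eta
$$
equals $\sigma_i\cdot(h_e\circ\Phi_i)\,\bar d_i$. We integrate it against
$\chi(\zeta/c_1)/\bar d_i$. By the mean value property the result is a fixed
multiple of $b_i$. Integrating by parts, using (\ref{deriv}) and summing over
the disjoint cores, we find
$$
c|b|^2\le Q(\eta)+\|\eta\|^2=\langle\alpha,\eta\rangle
\le C|b|\Bigl(\int_U|\eta|^2e^{-2\phi}dm\Bigr)^{1/2}.
$$
So $b\mapsto\eta$ is injective, and (a) follows.

By (\ref{core}), a point $y$ of a core lies in $\cR_n^q(2,cR_*)$. Let $\Phi$ be
its chart. Choose a linear map $A:\C^q\to\C^n$ such that $\Phi'(0)A$ is an
isometry onto a subspace on which $\phi''(y)\le2$. Then $\|A\|\le C$. By the
Cauchy estimates, $F(\zeta)=\Phi(sA\zeta)$ is an analytic ball of radius $2s/3$
and cost $O(s^2)$ for a small constant $s$. This proves (b).
\end{proof}

We can now prove the main result. Let $\cN(\lambda)$ be the number of
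eigenvalues of $\Box_q$ below $\lambda$, let $\cN_T(\lambda)$ be the number of
singular values of $T_q$ above $\lambda^{-1/2}$, and recall $M(\lambda)$ from
(\ref{vol}).

\begin{Theorem}\label{main}
Let $\phi$ be a plurisubharmonic polynomial on $\C^n$ and let $1\le q\le n$. The
following are equivalent:
\begin{enumerate}
\item[(i)] $T_q$ is compact;
\item[(ii)] $T_q\in\cS^p$ for some $p<\infty$;
\item[(iii)] $\Box_q$ has discrete spectrum;
\item[(iv)] $\rho_q(z)\to0$ as $|z|\to\infty$.
\end{enumerate}
If they hold, there is a rational number $\kappa>n$ such that, for every
$\eps>0$ and all large $\lambda$, each of $\cN(\lambda)$, $\cN_T(\lambda)$ and
$M(\lambda)$ lies between $c\lambda^\kappa$ and $\lambda^{\kappa+\eps}$.

The operator $T_q$ never belongs to $\cS^{2n}$. For $p>2n$ it belongs to $\cS^p$
if and only if {\rm(\ref{crit})} holds.
\end{Theorem}

\begin{proof}
For $p>2n$, Fubini's theorem shows that the integral in (\ref{crit}) is
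comparable to
\begin{equation}\label{layer}
\int_0^\infty\lambda^{-p/2-1}M(\lambda)\,d\lambda .
\end{equation}
If $T_q$ is defined at a closed form $\eta$ with $Q(\eta)<\infty$, then
$\|\eta\|^2=\langle T_q\eta,\db^*\eta\rangle$. So the forms of Proposition
\ref{lower}(a) satisfy
\begin{equation}\label{sing}
\|T_q\eta\|\ge c\lambda^{-1/2}\|\eta\|.
\end{equation}

Suppose first that $\cG_\lambda$ is unbounded for some $\lambda$. Then it
contains infinitely many points whose charts are disjoint. By (\ref{sing}),
$T_q$ is not compact, so (i), (ii) and (iii) fail. By Proposition \ref{lower}(b)
and (C1), condition (iv) fails and $M(C\lambda)=\infty$. Thus (\ref{crit}) fails
for every $p>2n$, and the theorem holds in this case.

Suppose now that every $\cG_\lambda$ is bounded. These sets form a semialgebraic
family, so $\cG_\lambda\subset B(0,\lambda^{K_1})$ for some $K_1\ge1$ and all
large $\lambda$. On the other hand, Lemma \ref{renorm}(a) applied to affine maps
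shows that $\cG_\lambda\supset B(0,\lambda^c)$ for large $\lambda$. The integral
$V(\lambda)=\int_{\cG_\lambda}\det\varphi_\lambda''\,dm$ is the volume of a
semialgebraic subgraph. By Theorem \ref{clr},
$$
V(\lambda)\sim c\lambda^\kappa(\log\lambda)^\ell,\qquad
\kappa\in{\mathbb Q},\quad\kappa>n,\quad\ell\ge0 .
$$
By (C3) and (C1), Proposition \ref{lower} applies with $J\ge cV(\lambda)$. Hence
\begin{equation}\label{low}
M(C\lambda)\ge cV(\lambda)\quad\hbox{and, if $T_q$ is compact,}\quad
\cN_T(C\lambda)\ge cV(\lambda).
\end{equation}

Let $|z_0|=10t$ be large. We apply Proposition \ref{local} to
$\phi(z_0+\cdot)$, with $\eps=\delta$ and $\mu=t^\delta$, where
$\delta=1/(3K_1)$. The set $\cG_{\lambda'}$ does not meet $B(z_0,3t)$, so $V=0$.
It follows that $\rho_q(z_0)\le t^{-\delta/2}$, and that
$Q(\alpha)\ge t^\delta\|\alpha\|^2$ for test forms supported in $B(z_0,t)$. The
first inequality gives (iv). The second, with (\ref{ims}), gives
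\begin{equation}\label{confine}
Q(\alpha)\ge\int(c|z|^\delta-C)|\alpha|^2e^{-2\phi}dm
\end{equation}
for all test forms.

Now let $\lambda$ be large, put $t=\lambda^{2/\delta}$, and apply Proposition
\ref{local} to $\phi$ with $\mu=2\lambda$. The set $\{\rho_q^{-2}<\lambda\}$ lies
in $B_{1/2}$, so $M(\lambda)\le t^\eps V(\lambda')$. Next use (\ref{ims}) with
two functions, one supported in $B_1$ and the other vanishing on $B_{1/2}$. By
(\ref{confine}) we find that $Q\ge\lambda$ on a space of test forms of
codimension at most $t^\eps V(\lambda')$. So (iii) holds, and
$$
\cN_T(\lambda)\le\cN(\lambda)\le t^\eps V(\lambda').
$$
Here $\lambda\le\lambda'\le2t^\eps\lambda$, and $\eps>0$ is arbitrary. Together
with (\ref{low}) this proves the bounds for $\cN$, $\cN_T$ and $M$. In
particular $T_q\in\cS^p$ if and only if $p>2\kappa$. The same condition is
necessary and sufficient for (\ref{layer}) to converge at infinity.

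It remains to check convergence at $0$, for which it is enough that $\rho_q$ be
bounded. If it were not, then by (iv) there would be analytic balls $F$ of cost
less than $1$, with bounded centers and radii $s\to\infty$. They satisfy
$\int_{\B/2}\Delta(\phi\circ F)\le C$, and $|F|\ge cs$ on a fixed small shell
$c'<|\zeta|<2c'$. The analytic balls $F(\zeta+\cdot/s)$ have radius $1$, and
their cost, averaged over $\zeta$ in the shell, is $O(s^{-2})$. This contradicts
(iv).
\end{proof}

\noindent{\bf Example.} On $\C^2$ let $\phi=|z_1|^4+|z_2|^4+|z_1z_2|^{2d}$ with
$d\ge2$. The smallest Levi eigenvalue vanishes on both axes. The cost of a disc
$F$ is the sum of the variances of $F_1^2$, $F_2^2$ and $(F_1F_2)^d$ on the
circle. If it is less than $1$, then $F_1^2$, $F_2^2$ and $F_1F_2$ have bounded
oscillation on $\frac12\D$. So $\rho_1(z)\le C/|z|$ for large $z$. Discs in the
curves $z_1z_2=\mathrm{const}$ give the reverse inequality. The determinant in
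(\ref{crit}) is $O(|z|^{4d})$, and it has this order where $|z_1|\sim|z_2|$.
Therefore $T_1\in\cS^p$ if and only if $p>4d+4$.
\bigskip

Since Propositions \ref{local} and \ref{lower} are uniform in the polynomial,
they also apply to smooth weights. Let $\phi$ be a $C^\infty$ plurisubharmonic
function on an open set $\Omega\subset\C^n$, and define $Q$ and $\rho_q$ with
the weight $\nu\phi$, using analytic balls in $\Omega$. For an open set
$U\Subset\Omega$, let $\cN_\nu(\lambda,U)$ be the number of Dirichlet
eigenvalues of $\Box_q$ on $U$ below $\lambda$, and let
$$
M_\nu(\lambda,U)=\int_{U\cap\{\rho_q^{-2}<\lambda\}}\det(\nu\phi''+\lambda I)\,dm .
$$

\begin{Theorem}\label{smooth}
Let $U\Subset U'\Subset\Omega$ and $\eps>0$. For all sufficiently large $\nu$
and all $\lambda\ge1$,
$$
\cN_\nu(\lambda,U)\le\nu^\eps M_\nu(\nu^\eps\lambda,U'),\qquad
M_\nu(\lambda,U)\le\nu^\eps\cN_\nu(\nu^\eps\lambda,U').
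$$
\end{Theorem}

\begin{proof}
Put $t=\nu^{\eps/6}$ and $\lambda_1=t^4\lambda$, and fix an even
$D>2+6/\eps$. Choose points $z_i\in\overline U$ and balls
$B^i_s=B(z_i,st\lambda_1^{-1/2})$ such that the $B^i_{1/2}$ cover $U$ and the
$B_5^i\subset U'$ have bounded overlap. The Taylor polynomial of $\phi$ of
degree $D-1$ at $z_i$ has Levi form at least $-C|z-z_i|^{D-2}$ on all of $\C^n$.
Adding $C|z-z_i|^D$ and multiplying by $\nu$, we obtain a plurisubharmonic
polynomial $p_i$.

In the variable $\lambda_1^{1/2}(z-z_i)$ the ball $B^i_s$ becomes $B_s$, the
coefficients of $p_i$ are at most $t^K$ for a fixed $K$, and
$p_i-\nu\phi=o(1)$ in $C^2(B_5)$. So on $B_5$ the two weights give costs and
Levi forms that differ by $o(1)$. After multiplication of the forms by
$e^{p_i-\nu\phi}$, the values of $Q^{1/2}$ differ by $o(1)\|\alpha\|$.

Apply Proposition \ref{local} to each rescaled $p_i$, with $\mu=4$ and exponent
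$1/2$, and call the resulting integrals $V_i$. Using (\ref{ims}) we get
$$
\cN_\nu(\lambda_1,U)+M_\nu(\lambda_1,U)\le Ct\sum_iV_i .
$$
Next apply (C3), (C1) and Proposition \ref{lower} to $p_i$, multiplying the
forms $\eta$ by a cutoff supported in $B_5$ and equal to $1$ on $B_4$. This gives
$$
V_i\le C\cN_\nu(Ct\lambda_1,B_5^i),\qquad V_i\le CM_\nu(Ct\lambda_1,B_5^i).
$$
Some disjoint subfamily of the balls $B_5^i$ carries a fixed fraction of
$\sum V_i$. We sum over this subfamily and use that $Ct^5\le\nu^\eps$.
\end{proof}

\end{document}
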